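# A Tracy–Widom law for CCA and MANOVA without distributional assumptions

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $A$ and $B$ be deterministic symmetric $N\times N$ matrices with zero diagonals, zero row sums and $\operatorname{tr}A^2=\operatorname{tr}B^2=N$. Let $\Pi$ be a uniform random permutation matrix. We prove that the $(N+1)$th largest eigenvalue of
$$H=\begin{pmatrix}A&\Pi\\ \Pi^T&B\end{pmatrix}$$
is asymptotically Tracy–Widom, with center zero and a scale determined by $\operatorname{tr}A^3+\operatorname{tr}B^3$. The hypotheses are three numerical inequalities. The matrices may be dense, sparse or a mixture of the two, and their rows may have unequal norms.

For hat matrices with the leverages deleted, this eigenvalue is an affine invariant version of Roy's largest root. It gives tests in canonical correlation analysis (CCA) and one-way MANOVA whose Tracy–Widom calibration is valid uniformly over all distributions of the data. No moments, independence of coordinates or equality of leverages are assumed. On Gaussian data the test detects every fixed spike above the threshold of Roy's test.

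## 1 Introduction

When the dimensions are comparable to the sample size, the null distribution of Roy's largest root is approximated by the type 1 Tracy–Widom law $F_1$. Johnstone [12] proved this for Gaussian data, and Han, Pan and Zhang [10] treated F matrices with independent entries. Han, Pan and Yang [9] gave one matrix model for CCA, MANOVA and regression, in which one data matrix is a linear image of independent entries with all moments. Yang [21] proved the CCA result under a fourth order tail condition on both samples. Recent work covers regularized roots [14] and sample covariance matrices whose columns have concentrated quadratic forms [6].

The goal of this line of work is a test that can be trusted when the distribution of the data is unknown. The classical root cannot provide one. Let $P_X,P_Y$ be the projections onto the spans of the centered rows of data matrices $X_{M_1\times N}$ and $Y_{M_2\times N}$. Their diagonal entries are the leverages, and the largest sample canonical correlation is $\|P_XP_Y\|$. If one observation has leverage at least $1-\varepsilon$ in both samples, then $\|P_XP_Y\|\ge1-2\varepsilon$. The models of [9, 12, 21] avoid this by making the leverages of at least one sample nearly equal.

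We remove the leverages instead. Delete the diagonals of $P_X$ and $P_Y$, center and normalize to get $A$ and $B$, and consider
$$\begin{pmatrix}A&I\\ I&B\end{pmatrix}.\tag{1.1}$$
With equal leverages, this matrix is singular precisely when a canonical correlation equals an edge of Wachter's law. Under independence it has the same spectrum in law as $H$, conditionally on the unordered samples. We show that zero remains a Tracy–Widom edge when the leverages are unequal.

This has three uses. First, it gives a test whose only hypotheses can be checked on the observed data. Secondly, it covers data for which the classical root is degenerate, such as sparse contingency tables. Thirdly, $A$ and $B$ need not come from projections, so kernel and nearest neighbor matrices are allowed.

The closest probabilistic result is edge universality for random regular graphs, due to Huang, McKenzie and Yau [11]. That model is analogous to $A$ and $B$ being direct sums of identical blocks, and the proof uses the Green function of the regular tree. For clique blocks, $H$ is related to the Bethe Hessian of [16], whose negative outliers were counted in [19, 7]. Deleting leverages is the jackknife device of [1], and the centering is that of [20].

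Section 2 states the main theorem. Sections 3 and 4 give the applications. Section 5 reduces the theorem to a local law and to loop equations, which are proved in Sections 6 and 7.

## 2 Main result on $H$

Write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_\infty$ for the largest absolute entry. Fix $C_0\ge1$ and $\rho_0<1$.

**Condition 1.** The real symmetric matrices $A,B$ have zero diagonals and zero row sums, $\operatorname{tr}A^2=\operatorname{tr}B^2=N$, and
$$\text{(i) }\|A\|,\|B\|\le C_0,\qquad\text{(ii) }\|A\|_\infty\|B\|_\infty\le\rho_0,\qquad\text{(iii) }\gamma:=\frac{\operatorname{tr}A^3+\operatorname{tr}B^3}{2N}\ge\frac1{C_0}.$$

If $\gamma<0$, we replace $(A,B)$ by $(-A,-B)$. Thus (iii) only excludes $\gamma\approx0$.

**Theorem 2.1.** *Suppose Condition 1 holds for every $N$. Let $\lambda_1\ge\dots\ge\lambda_{2N}$ be the eigenvalues of $H$, and put $\ell=\gamma^{1/3}(2N)^{-2/3}$. For fixed $k$, the vector $\ell^{-1}(\lambda_{N+1},\dots,\lambda_{N+k})$ converges in law to the $k$ largest points of the $\mathrm{Airy}_1$ process. In particular,*
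$$\lim_{N\to\infty}\mathbb P(\lambda_{N+1}\le\ell s)=F_1(s).$$

The sequence $(A,B)$ is arbitrary, so the convergence is uniform over Condition 1 and over $s$.

**Remark 1.** Inequality (ii) prevents short cycles from creating outliers, as does the entry condition in [18]. Given (i), it holds whenever the entries of one of the two matrices tend to zero.

**Remark 2.** Theorem 2.1 does not contain the results of [9, 21]. It concerns a different statistic, and it does not cover regression with nuisance covariates.

## 3 The matrix $H$ in CCA

For a symmetric matrix $C$, let $\varrho_i=\sum_{j\ne i}C_{ij}$ and define
$$\widetilde C_{ii}=0,\qquad\widetilde C_{ij}=C_{ij}-\frac{\varrho_i+\varrho_j}{N-2}+\frac{\sum_l\varrho_l}{(N-1)(N-2)}\quad(i\neq j).$$
Then $\widetilde C$ has zero row sums. Let $A$ and $B$ be $\widetilde P_X$ and $\widetilde P_Y$, normalized so that $\operatorname{tr}A^2=\operatorname{tr}B^2=N$. More generally, $A$ and $B$ may be any permutation equivariant functions of $X$ and $Y$ respectively. Let $\mathcal C$ be the observable event that Condition 1 holds. Let $\mathsf T$ be the $(N+1)$th largest eigenvalue of (1.1), divided by $\ell$.

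**Corollary 3.1.** *Uniformly over all dimensions and all laws of $(X,Y)$ that are invariant under permutations of the columns of $Y$,*
$$\sup_s\big|\mathbb P(\mathsf T\le s,\ \mathcal C)-F_1(s)\mathbb P(\mathcal C)\big|\to0.$$
*Hence the test that rejects when $\mathcal C$ holds and $\mathsf T>F_1^{-1}(1-\alpha)$ has level at most $\alpha+o(1)$ for every pair of independent random vectors.*

*Proof.* We may replace $B$ by $\Pi B\Pi^T$, which changes neither $\mathcal C$ nor $\ell$. Then (1.1) is orthogonally similar to $H$. Condition on $X,Y$ and apply Theorem 2.1. ∎

For hat matrices, Condition 1 is explicit. With leverages $h_i$, put
$$v_X=\frac1N\sum_ih_i(1-h_i),\qquad\gamma_X=\frac1{Nv_X^{3/2}}\sum_ih_i(1-h_i)(1-2h_i).$$
The matrix $\widetilde P_X$ differs from $P_X-\operatorname{diag}(h)$ by $O(1/N)$ entrywise. Expanding the traces shows that $\mathcal C$ holds, for large $N$ and suitable constants, if
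$$v_X,v_Y\ge c,\qquad\max_{i\ne j}|(P_X)_{ij}|\max_{i\ne j}|(P_Y)_{ij}|\le(1-c)\sqrt{v_Xv_Y},\qquad|\gamma_X+\gamma_Y|\ge c.\tag{3.1}$$

The next result shows that the detection threshold of Roy's test is retained.

**Proposition 3.2.** *Suppose the leverages of $X$ and $Y$ tend uniformly to $c_1,c_2>0$, with $c_1+c_2<1$. Put $r_+=\sqrt{c_1(1-c_2)}+\sqrt{c_2(1-c_1)}$. If $\|P_XP_Y\|\ge r_++\varepsilon$, then $\mathsf T\ge c(\varepsilon)N^{2/3}$ for large $N$.*

*Proof.* Here $\gamma$ has a positive limit. Put $v_a=c_a(1-c_a)$. On $\mathbf 1^\perp$, up to $o(1)$ in norm, $A=(P_X-c_1)/\sqrt{v_1}$ and $B=(P_Y-c_2)/\sqrt{v_2}$. Decompose the two projections into blocks of dimension one and two. A two-dimensional block with canonical correlation $r$ gives a $4\times4$ matrix $H(r)$ with determinant
$$2-\operatorname{tr}AB=(r_+^2-r^2)/\sqrt{v_1v_2}.$$
The one-dimensional blocks give the summands of $H(0)$ and $H(1)$. These have signature $(1,1)$, except that a common range vector gives $(2,0)$. Hence $H(r)$ has signature $(2,2)$ for $r<r_+$ and $(3,1)$ for $r>r_+$. At $r_+$ its kernel is simple, because $A$ and $B$ do not commute there.

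By compactness, each block of dimension $m$ supplies at least $m$ eigenvalues above some $c(\varepsilon)>0$. The block of the largest correlation supplies one more, and the constant vectors supply the eigenvalue $1$. ∎

Consider Gaussian data with a fixed number of nonzero population canonical correlations. By [2], the proposition applies with probability tending to one if the largest squared one exceeds $\sqrt{c_1c_2/((1-c_1)(1-c_2))}$. Also (3.1) holds with probability tending to one, so the test is consistent.

## 4 The matrix $H$ in MANOVA and contingency tables

In one-way MANOVA, $Y$ is the matrix of indicators of groups of sizes $n_1,\dots,n_g$. Up to $O(1/N)$,
$$v_Y=\frac1N\sum_k\Big(1-\frac1{n_k}\Big),\qquad v_Y^{3/2}\gamma_Y=\frac1N\sum_k\Big(1-\frac1{n_k}\Big)\Big(1-\frac2{n_k}\Big).$$
Exchanging the roles of the two samples gives the following.

**Corollary 4.1.** *The conclusion of Corollary 3.1 holds uniformly over all one-way designs and all common distributions of the independent observations.*

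When (3.1) fails because of large entries, one may clip them. For example, let $x$ and $y$ be independent and uniform on about $N/a$ and $N/b$ categories. With probability tending to one, some observation is alone in its category in both samples, so Roy's root equals $1$.

Instead center and normalize $C_{ij}=1\{x_i=x_j\}/\max(n_{x_i},m)$, where $n_x$ is the size of category $x$, and do the same for $y$. Category sizes are asymptotically Poisson, so (i) and (iii) hold. As $N\to\infty$ and then $m\to\infty$, the left side of (ii) tends to $(ab)^{-1/2}$. Thus $\mathsf T$ is asymptotically Tracy–Widom whenever $ab>1$ and $m$ is a large constant. This is the whole range in which the table has a giant connected component.

## 5 Appendix

### 5.1 Outline of the proof of Theorem 2.1

Write $H=W+K$, where $K=A\oplus B$ and $W$ is the matrix of a uniform perfect matching between two sets $I_1,I_2$ of size $N$. Let $P_\alpha$ and $\mathbf 1_\alpha$ be the coordinate projection and the indicator of $I_\alpha$, and put $\bar\alpha=3-\alpha$.

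The space $\mathcal V=\{\mathbf 1_1,\mathbf 1_2\}^\perp$ is invariant, and $H$ has eigenvalues $\pm1$ on $\mathcal V^\perp$. Let $G(z)$ be the resolvent of $H|_{\mathcal V}$, extended by zero. Write $G_{uv}=u^TGv$ and $s(w)=\ell\operatorname{tr}G(\ell w)$.

The main step is a local law, proved by Gaussian elimination of the matched pairs in random order. Stopping times then handle short cycles, and the signs of the pivots identify the index $N+1$. Elimination in random order was analyzed by martingales in [13], for approximate Laplacian solvers, and resolvent martingales appear in [17]. We then derive loop equations by switching, as in [3, 11], and identify the limit by [4].

Throughout, $\delta>0$ is a small absolute constant and $N$ is large. Exponents denoted by $C$ are absolute. Multiplicative constants may depend on $C_0,\rho_0,\delta$.

### 5.2 Local law and loop equations

Call a random variable $\xi$ *small on $\mathcal G$* if
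$$\mathbb E|\xi|^21_{\mathcal G}\le N^{-2/3+C\delta},\qquad\mathbb E|\xi|^41_{\mathcal G}\le N^{-1+C\delta}.$$
Put $E_0=N^{-2/3+2\delta}$ and $\mathbb D=\{w:|w|\le N^{3\delta},\ |\Im w|\ge N^{-\delta}\}$.

**Theorem 5.1 (local law).** *Let $\mathcal U$ be a deterministic set of at most $N^2$ vectors of norm $O(1)$. There is an event $\mathcal G$, determined by $\Pi$, with $\mathbb P(\mathcal G^c)\le N^{-2/3+C\delta}$, on which exactly $N$ eigenvalues of $H$ exceed $E_0$. For $u,v\in\mathcal U$, the variable*
$$\sup_{z\in\ell\mathbb D}\big(|G_{uv}(z)|+N^{-2/3}\|G(z)u\|^2\big)\tag{5.1}$$
*is small on $\mathcal G$.*

**Theorem 5.2 (loop equations).** *For a suitable $\mathcal U$ the following holds. Let $w,w_1,\dots,w_r$ have modulus at most $N^{3\delta}/2$ and distance at least $2N^{-\delta}$ from $\mathbb R$. Let $F=f(s(w_1),\dots,s(w_r))$, where $f$ and its first two derivatives are bounded by $1$. Then*
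$$\mathbb E\,1_{\mathcal G}\Big[(s(w)^2+s'(w)-w)F+2\sum_{w'}\partial_{w'}\frac{s(w)-s(w')}{w-w'}\,\frac{\partial F}{\partial s(w')}\Big]=O(N^{-1/20}).\tag{5.2}$$
*Here $w'$ runs over the $w_l$ and $\bar w_l$, and the derivatives of $F$ are Wirtinger derivatives.*

### 5.3 Fluctuation at the edge and universality

We use the case $\beta=1$ of the edge characterization of Bourgade and Huang [4].

**Theorem A.** *Let $s$ be a random Nevanlinna function whose representing measure is a locally finite sum of unit masses, and whose values have all moments. Suppose the expectation in (5.2), without $1_{\mathcal G}$, vanishes for all $r\ge0$, all nonreal points and $F=\prod_ls(w_l)$. Then the poles of $s$ form the $\mathrm{Airy}_1$ process.*

*Proof of Theorem 2.1.* We first extract moment bounds, following the idea of [5]. Let $y=\Im w>0$, $s=s(w)$ and $\mathsf P=s^2-w$. If $\varrho=\min_\pm|s\mp\sqrt w|$, then $|\mathsf P|\ge\varrho\max(\varrho,|\sqrt w|)$. Therefore
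$$(\Im s)^2\le|s|\Im s\le4|\mathsf P|+2|\sqrt w|\Im\sqrt w.$$
Apply (5.2) to a multiple of $F=\bar{\mathsf P}|\mathsf P|^{2p-2}\phi$, where $\phi=(1+|\mathsf P|^2/R^2)^{-p}$ and $R\geq1$. Its first derivatives are $O_p(|s||\mathsf P|^{2p-2}\phi)$. Also $|s'|\le\Im s/y$, and the divided differences in (5.2) are at most $\Im s/y^2$. Young's inequality gives
$$\mathbb E\,1_{\mathcal G}\min(|\mathsf P|,R)^{2p}\le C_{p,y}(1+|\sqrt w|\Im\sqrt w)^p+C_{p,y}N^{-1/20}(R+|w|)^{Cp}.\tag{5.3}$$

For fixed $w$, this shows that $s(w)$ is tight and that its limits have all moments. Hence $s$ is tight for locally uniform convergence, and its limits are Nevanlinna functions of the type in Theorem A. Equation (5.2) passes to the limit for compactly supported $f$, and then extends to monomials by dominated convergence. So the points $\lambda_a/\ell$ converge vaguely in law to $\mathrm{Airy}_1$.

Now take $w=x+\mathrm i$ with $4\le x\le E_0/\ell$. A point in $[x,x+1]$ forces $\Im s\ge1/2$, hence $|\mathsf P|\ge\sqrt x/4$. By (5.3) with $p=2$ and $R=\sqrt x$, this has probability at most $Cx^{-2}$ on $\mathcal G$. Thus the probability of a point in $[x_0,E_0/\ell]$ is at most $C/x_0+o(1)$. On $\mathcal G$, the largest eigenvalues not exceeding $E_0$ are $\lambda_{N+1},\lambda_{N+2},\dots$. The theorem follows. ∎

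## 6 Proof of the local law

### 6.1 Reduction to a subcritical matrix

**Proposition 6.1.** *Let $\kappa\asymp N^{-1/3+\delta}$. Let $\tilde A,\tilde B$ be symmetric, with zero row sums, norms $O(1)$, diagonal entries $O(\kappa)$ and traces $O(N\kappa^3)$. Suppose that*
$$\operatorname{tr}\tilde A^2\operatorname{tr}\tilde B^2=N^2(1+\kappa)^{-2},$$
*and that $\|\tilde A\|_\infty\|\tilde B\|_\infty$ is at most a constant less than $1$. Let $\mathcal U\subset\mathcal V$ be as in Theorem 5.1. Outside an event of probability $N^{-2/3+C\delta}$, the matrix $W+\tilde A\oplus\tilde B$ has signature $(N-1,N-1)$ on $\mathcal V$. On the same good event, its inverse $\tilde G$ has small entries $\tilde G_{uv}$ for $u,v\in\mathcal U$.*

*Proof of Theorem 5.1.* Work on $\mathcal V$, and let $E\in\{E_0,2E_0\}$. Put $\gamma_A=\operatorname{tr}A^3/N$, and similarly $\gamma_B$. Define
$$x_1=\sqrt{E/\gamma},\quad x_2=x_1+E-x_1^2\gamma_A,\quad Z=x_1P_1+x_2P_2,\quad\bar Z=x_2P_1+x_1P_2,$$
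$$R=(I+Z(K-E))^{-1},\qquad\tilde K=(K-E+\bar Z)R=\tilde A\oplus\tilde B.$$
Then $\|\tilde K-K\|=O(x_1)$, and expansion gives
$$N^{-1}\operatorname{tr}\tilde A=x_2-x_1-E+x_1^2\gamma_A+O(x_1^3),\qquad N^{-1}\operatorname{tr}\tilde A^2=1-2x_1\gamma_A+O(x_1^2).$$
The same formulas hold for $\tilde B$ with the roles exchanged. Both normalized traces are $O(x_1^3)$, so Proposition 6.1 applies with $\kappa\sim2\gamma x_1$.

Since $WZ=\bar ZW$,
$$(W+\tilde K)R^{-1}=(I+WZ)(H-E),\qquad G(E)=RZ+(1-x_1x_2)R\tilde GR.$$
The first identity also holds with $Z$ replaced by $\theta Z$, for $0\le\theta\le1$. It shows that invertibility is unchanged along this path, so $H-E$ has the signature of $W+\tilde K$. By the second identity, $G_{uv}(E)$ is small.

Thus exactly $N-1$ eigenvalues on $\mathcal V$ exceed $E_0$, and none lies in $[E_0,2E_0]$. Consequently
$$G_{uu}(2E_0)-G_{uu}(E_0)=E_0\langle u,G(E_0)G(2E_0)u\rangle,$$
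where the last operator is positive. For $z\in\ell\mathbb D$ and real $\lambda$, we have $|\lambda|+E_0\le N^{C\delta}|\lambda-z|$. So $|G(z)|^2$ and $|G(z)G(E_0)|$ are both dominated by $N^{C\delta}G(E_0)G(2E_0)$. The resolvent identity and Cauchy–Schwarz now show that (5.1) is small.

The good event constructed below also depends on an auxiliary random order. Let $\mathcal G$ consist of those $\Pi$ for which its conditional probability is at least $1/2$. This at most doubles all the bounds. ∎

### 6.2 The elimination chain

The rest of this section proves Proposition 6.1, and its notation is local.

Let $K^{[\xi]}$ be obtained from a matrix $K$ by multiplying its diagonal blocks by $\xi$ and $1/\xi$. This congruence fixes $W$ and commutes with the elimination below. We may therefore assume $\operatorname{tr}\tilde A^2=\operatorname{tr}\tilde B^2=N/(1+\kappa)$.

Start from
$$K=\tilde A\oplus\tilde B-N^{-1}(\mathbf 1_1\mathbf 1_2^T+\mathbf 1_2\mathbf 1_1^T),$$
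so that $W+K$ vanishes on $\mathcal V^\perp$. There are $\xi\asymp1$ and a constant $\rho<1$ such that $\hat K=K^{[\xi]}$ initially has entries at most $\rho$. Put $\check K=K^{[\sqrt\xi]}$.

Reveal the pairs of $W$ in uniformly random order. When $n$ pairs remain, the current matrix $K$ is indexed by the unmatched set $T=T_1\cup T_2$. The next pair $e=(i,j)$ is uniform on $T_1\times T_2$. With $\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}$, put
$$D=(\sigma+K_{ee})^{-1},\qquad\Delta=-K_{\cdot e}DK_{e\cdot},$$
$$K'=(K+\Delta)|_{T\setminus e},\qquad u'=(u-K_{\cdot e}Du_e)|_{T\setminus e}.$$
Here $u$ is a test vector, started from $\mathcal U$. By the Schur complement formula, $W+K$ is congruent to $(\sigma+K_{ee})\oplus(W'+K')$, and the relations $K\mathbf 1_\alpha=-\mathbf 1_{\bar\alpha}$ and $u\perp\mathbf 1_\alpha$ persist.

We run the chain down to $n_*=\lceil N\kappa^2\rceil$. Then
$$\tilde G_{uv}=\sum_{n>n_*}u_e^TDv_e+\langle u,(W+K)^{-1}v\rangle\big|_{n=n_*}.\tag{6.1}$$

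**Scales.** Put
$$t=\frac nN,\quad\omega=t+\kappa,\quad\beta=\frac t\omega,\quad L=\frac t{\omega^2},\quad d=N\omega^3,\quad\varsigma=N^\delta(\kappa+n^{-1/2}).$$
Let $\varphi=N^\epsilon$, where $\epsilon/\delta$ is a small absolute constant. For $n\ge n_*$,
$$L\ge\tfrac12,\quad n\beta=dL^2,\quad d\ge cN^{3\delta},\quad d^{-1/2}+n^{-1/2}\le N^{-\delta}\kappa/\omega,$$
$$\varsigma\le n^{-1/4},\qquad\beta\varsigma^2\le N^{3\delta}\kappa^2,\qquad\beta/n\le\kappa^2\le t.$$

**Regular states.** Let $k_a$ be the columns of $K$, and define
$$r_a=\|k_a\|^2,\qquad S_{p,\alpha}=\operatorname{tr}P_\alpha K^p,\qquad S_p=\operatorname{tr}K^p,\qquad V_p=\sum_aK_{aa}^p,$$
$$Q_\alpha=\sum_{a\in T_\alpha,\,b\ne a}\check K_{ab}^4,\qquad U=\sum_{a\ne b}(|\hat K_{ab}|-\rho)_+^4.$$
Let $c_1=(1-\rho)/10$, and let $C_1$ be a large constant. A state is *regular* if the following hold.

- **(R1)** $\|\hat K\|_\infty\le C_1$, $\max_ar_a\le\varphi$, and $\|u\|^2\le\varphi^6$ for all test vectors.
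- **(R2)** $V_2\le N^\delta(1+n\kappa^2)$, $V_4\le N^\delta$, $U\le N^{2\delta}$, and $Q_\alpha\le\rho nt^{c_1}$.
- **(R3)** $|S_{1,\alpha}|\le N^{1-2\delta}\kappa^2$, $|S_{2,\alpha}/(n\beta)-1|\le N^{-\delta/2}\kappa/\omega$, $|S_{3,\alpha}|\le\varphi^{10}dL^3$, and $S_4\le\varphi^{100}dL^4$.

The initial state is regular, with $Q_\alpha\le(\rho^2+o(1))N$.

Put $\bar a=\max_\alpha|S_{1,\alpha}|/n$ and $q=n^{-1}\sum_{a,b}K_{ab}^4$. In a regular state $\|K\|\le S_4^{1/4}\le\varphi^{25}d^{1/4}L$. Substitution gives
$$\bar a\|K\|\le N^{-\delta}\kappa/\omega,\qquad\|K\|n^{-1/2}\le N^{-\delta/2},\qquad n\beta\bar a^2\le1,$$
$$\bar a^2\le V_2/n\le N^{-\delta}\varsigma^2,\qquad q\le Ct^{c_1}.\tag{6.2}$$

**Pivots.** Put $\rho'=(1+\rho)/2$. A pivot is *good* if $|K_{ij}|\le\rho'$ and $|K_{ii}K_{jj}|\le(1-\rho')^2/2$. Then $\sigma+K_{ee}$ has signature $(1,1)$ and $\|D\|\le C$.

We stop at the first irregular state or bad pivot. At a bad pivot, we put $D=0$ in the increment formulas below. In either case, with $\chi=|K_{ij}|+|K_{ii}K_{jj}|$,
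$$D=\begin{pmatrix}-K_{jj}&1\\1&-K_{ii}\end{pmatrix}+\tilde D,\qquad|\tilde D_{ij}|\le C\chi,\quad|\tilde D_{ii}|\le C\chi|K_{jj}|,\quad|\tilde D_{jj}|\le C\chi|K_{ii}|.$$

Let $\mathbb E_n$ average over the next pair, and let $\mathbb E_j$ average over $j$ with $i$ fixed. Regularity gives
$$\mathbb E_n\chi^2\le C/n,\qquad\mathbb E_j\chi^2\le\varsigma^2,\qquad\mathbb E_j\chi|K_{jj}|\le n^{-1/2},\qquad\mathbb E_n\chi^2K_{jj}^2\le Cn^{-3/2}.\tag{6.3}$$
Put $\Sigma(u)=\sum_\alpha|\langle u,\mathbf 1_\alpha\rangle|$. This is $1$ for columns and $0$ for test vectors. Independence of $i,j$ and Cauchy–Schwarz give, for predictable $u,v$ and $p=2,4$,
$$n|\mathbb E_nu_e^TDv_e|\le C\Sigma(u)\Sigma(v)/n+C(\bar a+n^{-1/2})\|u\|\|v\|,\tag{6.4}$$
$$n\mathbb E_n|u_e^TDv_e|^p\le\frac Cn\|u\|_p^p\|v\|_p^p+\frac{CV_p}n\sum_a|u_av_a|^p.\tag{6.5}$$

**Two tools.** Write $\mathcal D\Psi=n\mathbb E_n(\Psi'-\Psi)$. The symbol $\vartheta$ denotes any rate $C(t^c+1/\log N)$ with $c>0$, so that $\sum_n\vartheta/n\le C$. Expectations at time $n$ are restricted to the event that the chain has not stopped.

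If $\Psi\ge0$ and $\mathcal D\Psi\le(-k+\vartheta)\Psi+f$, iteration gives
$$\mathbb E\Psi_n\le Ct^k\Big(\Psi_N+\sum_{m>n}t_m^{-k}\mathbb Ef_m/m\Big).\tag{6.6}$$
The same holds with $k(\beta-1)$ in place of $-k$ and $\beta$ in place of $t$, because $\beta_{n-1}/\beta_n=1-(1-\beta)/n+O(n^{-2})$.

Suppose a martingale has increments $O(h)$ and conditional variances $O(h^2/n)$. By Freedman's inequality [8], it stays below $\varphi h$ with probability at least $1-N^{-100}$.

We now show that the chain stops before $n_*$ with probability at most $N^{C\delta}\kappa^2$.

### 6.3 The entries

The components of $DK_{ei}$ are $O(\chi)$ and $O(|K_{ii}|)$. Hence $|\Delta_{ib}|\le C(\chi|K_{ib}|+|K_{ii}K_{jb}|)$. Define
$$\mu_{ab}=n|\mathbb E_n\Delta_{ab}|+n\mathbb E_n|\Delta_{ab}|1\{a\in e\text{ or }b\in e\},\qquad v_{ab}=n\mathbb E_n\Delta_{ab}^2.$$
By (6.3)–(6.5),
$$\mu_{ab}\le\varphi^C\varsigma,\qquad v_{ab}\le\varsigma^2,$$
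$$\mu_{aa}\le C\big((\bar a+n^{-1/2})r_a+n^{-1}+\varsigma|K_{aa}|\big),\qquad v_{aa}\le\varsigma^2r_a.\tag{6.7}$$

**Diagonal entries.** Each is removed with probability $1/n$. By (6.5), $\sum_an\mathbb E_n\Delta_{aa}^p\le C\varphi\beta+CqV_p$ for $p=2,4$. Expand $(K_{aa}+\Delta_{aa})^p$ and treat the mixed terms by Young's inequality with weight $1/\log N$. Using (6.7), $n\beta\bar a^2\le1$ and $n\varsigma^4\le1$, we get
$$\mathcal DV_2\le(-1+\vartheta)V_2+\varphi^C,\qquad\mathcal DV_4\le(-1+\vartheta)V_4+\varphi^C\beta.\tag{6.8}$$

**Off-diagonal entries.** Each is removed with probability at least $(2-1/n)/n$. We compute with $\check K$ for $Q_\alpha$ and with $\hat K$ for $U$.

Write $x=K_{ab}$ and $y=\Delta_{ab}=y_++y_-+y_0$, where $y_+=-K_{ai}K_{bj}$ and $y_-=-K_{aj}K_{bi}$. Then
$$|y_0|\le C\big(\chi|y_+|+\chi|y_-|+|K_{jj}K_{ai}K_{bi}|+|K_{ii}K_{aj}K_{bj}|\big).$$
Since $n\mathbb E_n\chi^4\le C(\beta+V_4)$, direct summation gives
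$$\sum_{a,b}n\mathbb E_n\big(y_0^4+y_+^2y_-^2+x^2y^4\big)\le\varphi^C(\beta+V_4).\tag{6.9}$$

For $Q_\alpha$, use
$$(x+y)^4\le x^4+4x^3y+(1+c_1)(y_+^4+y_-^4)+C(x^2y^2+y_0^4+y_+^2y_-^2).$$
The terms $y_\pm^4$ contribute at most $(1+c_1)Q_\alpha\max(Q_1,Q_2)/n$. Also $|x|^3\mu_{ab}+x^2v_{ab}\le x^4/\log N+\varphi^C\varsigma^2x^2$. Hence
$$\mathcal DQ_\alpha\le\big(-2+(1+c_1)\rho t^{c_1}+C/\log N\big)Q_\alpha+N^{4\delta}n\kappa^2+\varphi^CV_4.\tag{6.10}$$

For $U$, the function $\psi(x)=(|x|-\rho)_+^4$ satisfies
$$\psi(x+y)\le\psi(x)+\psi'(x)y+C\big(\psi(x)^{1/2}y^2+x^2y^4+\psi(y)\big),$$
$$\psi(y)\le C\big(\psi(y_+)+\psi(y_-)+y_+^2y_-^2+y_0^4\big),\qquad\psi(xx')\le C\big(\psi(x)x'^4+x^4\psi(x')\big).$$
For the first inequality, separate the cases $|x|<\rho/2$ and $|x|\ge\rho/2$. For the last, note that $|xx'|>\rho$ forces one factor to exceed $\sqrt\rho>\rho$.

The terms $\psi(y_\pm)$ contribute $CqU$. At most $Cn\beta$ entries have $\psi(x)>0$. For each of them, $|\psi'(x)|\mu_{ab}+\psi(x)^{1/2}v_{ab}\le\psi(x)/\log N+\varphi^C\varsigma^4$. With (6.9), this gives
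$$\mathcal DU\le(-2+\vartheta)U+\varphi^C(\beta+V_4).\tag{6.11}$$

Applying (6.6) successively to (6.8), (6.11) and (6.10), we obtain
$$\mathbb E(V_4+U)\le\varphi^C\beta,\qquad\mathbb Eq\le N^{C\delta}t.\tag{6.12}$$

**Preservation of (R2).** Let $\Psi$ be one of these potentials, and let $\bar\Psi\ge N^\delta$ be its bound in (R2). Let $M$ be its symmetric gradient with respect to $K$. Cauchy–Schwarz and (R1) give
$$\|M\|\le C\varphi,\qquad\|MK\|_F^2\le\varphi\sum_a\Big(\sum_b|M_{ab}|\Big)^2\le C\varphi^2\Psi.$$
The linear part of $\Psi'-\Psi$ is $-\operatorname{tr}D(KMK)_{ee}$. It is bounded by $\varphi^C$, and $n$ times its conditional second moment is at most
$$C(\|K\|^2/n+\varphi V_2/n)\|MK\|_F^2\le\Psi.$$
The other parts are the Taylor remainders and the removed terms. They are bounded by $\varphi^C$, and the preceding estimates bound their conditional absolute mean by $C\bar\Psi/n$.

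By Freedman's inequality, the martingale part of $\Psi/\bar\Psi$ therefore stays below $N^{-\delta/3}$. For $V_2,V_4,U$, this ratio starts at $o(1)$ and remains $o(1)$ by (6.8) and (6.11). For $Q_\alpha$, it starts below $\rho+o(1)$ and increases by at most $o(1)$, by (6.10) and $-1+c_1+(1+c_1)\rho<0$. So (R2) is preserved.

**Pivots and the largest entry.** Here we work with $\hat K$. Choose a small constant $\eta$ after $C_1$. Mark an index if its diagonal entry exceeds $\eta$ in modulus, or if another entry of its row exceeds $\rho'$. At most $C(U+V_4)$ indices are marked.

Call $e$ *dangerous* if one of its indices is marked and at least one of the following holds:

- the other index is marked;
- $|K_{ij}|>\eta$;
- $\max_a|\hat K_{ai}\hat K_{aj}|>\eta$.

Bad pivots are dangerous. By (R1) and (R2), a dangerous pair has conditional probability at most $N^{C\delta}(U+V_4)/n^2$. By (6.12), the total probability is at most $N^{C\delta}\kappa^2$.

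Suppose $e$ is not dangerous. If neither index is marked, the increments are bounded by a constant depending only on $\rho$. If $i$ is marked, then for $a,b\notin e$,
$$|\hat\Delta_{ab}|\le|\hat K_{ai}\hat K_{bj}|+|\hat K_{aj}\hat K_{bi}|+|\hat K_{ii}\hat K_{aj}\hat K_{bj}|+O(\eta).$$
Each term is at most $\rho'C_1$. For every $a$, one of $|\hat K_{ai}|,|\hat K_{aj}|$ is at most $\sqrt\eta$, so two of the three terms are $O(\sqrt\eta)$. For large $C_1$ and small $\eta$, all increments are thus at most $C_1-2$.

Consider $U_*=\sum_{a,b}(|\hat K_{ab}|-C_1+1)_+^2$, which starts at zero. Before the first dangerous step, only entries exceeding $1$ can change it, and there are at most $C(U+V_4)$ of these. Counting only their changes, (6.7) gives
$$\mathcal DU_*\le\vartheta U_*+\varphi^C\varsigma^2(U+V_4).$$
By (6.12) and the supermartingale inequality, $U_*$ reaches $1$ with probability at most $N^{C\delta}\kappa^2$. This preserves $\|\hat K\|_\infty\le C_1$.

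### 6.4 The columns and test vectors

For a predictable vector $u$, put $r=\|u\|^2$ and $g=Du_e$. Since $u_e-K_{ee}g=\sigma g$,
$$r'-r=-2(Ku)_e^Tg+g^T(K^2-I)_{ee}g.$$
Apply (6.4) to the first term. In the second, replacing $g$ by $\sigma u_e$ costs $O(\varphi\varsigma r)$ in $\mathcal Dr$, because $n\mathbb E_n\|g-\sigma u_e\|^2\le C\varsigma^2r$. Also $n|\mathbb E_nu_iu_j(K^2)_{ij}|\le\|K\|^2r/n$. Thus
$$\mathcal Dr\le(\beta-1+\vartheta)r+C\Sigma(u)^2/n.\tag{6.13}$$
With $\hat r_a=1+r_a$, the quantity $|r'-r|$ is at most a constant times
$$u_j^2\hat r_i+|u_j(Ku)_i|+|K_{jj}|\big(u_i^2\hat r_i+|u_i(Ku)_i|\big),\tag{6.14}$$
plus the same expression with $i,j$ exchanged. In particular,
$$n\mathbb E_n(r'-r)^2\le C\varphi^2\|u\|_4^4+N^{-\delta/2}r^2.\tag{6.15}$$

**Columns.** Fix a large integer $p$, and put $R_p=\sum_a\hat r_a^p$. Apply the binomial formula with $u=k_a$. Removing columns only decreases $R_p$, and the linear term is covered by (6.13). For $2\le m\le p$, we must sum $\hat r_a^{p-m}$ times the $m$th powers of the three terms in (6.14).

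Let $\langle\cdot\rangle$ average over $T$, and put $q_a=\|k_a\|_4^4\le C\hat r_a$. The first term contributes at most
$$C_pn\langle\hat r^{p-m}q_\cdot\rangle\langle\hat r^m\rangle\le C_pq^{(m-1)/(p-1)}R_p.$$
This follows from Hölder's inequality and $\langle\hat r\rangle\le C$, by interpolating each factor between its first moment and $\langle\hat r^p\rangle$.

Since $|(K^2)_{ai}|^2\le r_ar_i$, the second term contributes at most
$$\frac{C_p}n\sum_{a,i}(\hat r_a^{p-1}+\hat r_i^{p-1})(K^2)_{ai}^2\le\frac{C_p\|K\|^2}nR_p.$$
The third contributes at most
$$\frac{C_pV_2}n\sum_{a,i}K_{ai}^2(\hat r_a^p+\hat r_i^p)\le C_p\varsigma^2R_p.$$
Hence $\mathcal DR_p\le\vartheta R_p$. The bound $\max_ar_a\le\varphi$ fails with probability at most $C_pN\varphi^{-p}$, which is less than $N^{-10}$ for large $p$.

**Test vectors.** For large even $p$, put $\Phi=\|u\|_p^p+(r/\varphi^4)^{p/2}$. We claim that $\mathcal D\Phi\le\vartheta\Phi$. By homogeneity assume $\Phi=1$, so that $\|u\|_\infty\le1$ and $r\le\varphi^4$. The increments $y_b=-K_{be}Du_e$ satisfy
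$$n|\mathbb E_ny_b|\le\varphi^C\varsigma,\qquad n\mathbb E_ny_b^2\le\varphi^C\varsigma^2,\qquad n\mathbb E_n\sum_b|y_b|^p\le C_p(q+\varsigma^2)\|u\|_p^p.$$
This gives $\mathcal D\|u\|_p^p\le\vartheta$. Moreover $|r'-r|\le C\varphi^{5/2}$, so (6.13) and (6.15) give $\mathcal D(r/\varphi^4)^{p/2}\le\vartheta$. This proves the claim. Thus $r$ exceeds $\varphi^6$ with probability at most $C_p\varphi^{-p}$. A union bound over $\mathcal U$ completes the preservation of (R1).

**Decay.** For $p=4$, keep the removal term, and bound $y_b$ for $b\in e$ as in (6.7). This gives, for test vectors,
$$\mathcal D\|u\|_4^4\le(-1+\vartheta)\|u\|_4^4+\varphi^C\varsigma^2r.$$
For test vectors and columns, (6.13)–(6.15) give, for $k=2,4$,
$$\mathcal Dr^k\le(k(\beta-1)+\vartheta)r^k+\varphi^C\big(\|u\|_4^4+\Sigma(u)n^{-k}\big).$$
Now use (6.6), (6.12) and $t\le2\beta^2$. For test vectors we obtain successively
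$$\mathbb Er\le C\beta,\qquad\mathbb E\|u\|_4^4\le N^{C\delta}t,\qquad\mathbb Er^2\le N^{C\delta}\beta^2.\tag{6.16}$$
Summing the case $k=4$ over the surviving columns gives
$$\mathbb E\sum_ar_a^4\le N^{1+C\delta}\beta^4.\tag{6.17}$$

### 6.5 The traces

For a predictable matrix $M$, put
$$[M]=n^{-1}\|M\|_F+n^{-3/4}\Big(\sum_aM_{aa}^2\Big)^{1/2}.$$
Expanding the $2\times2$ traces and using (6.3) gives $\mathbb E_n(\operatorname{tr}DM_{ee})^2\le C[M]^2$, and
$$\mathbb E_n\operatorname{tr}DM_{ee}=\mathbb E_n(M_{ij}+M_{ji})-n^{-2}\sum_\alpha S_{1,\bar\alpha}\operatorname{tr}P_\alpha M+O(n^{-1/2}[M]),\tag{6.18}$$
$$\mathbb E_n\operatorname{tr}DM_{ee}DM'_{ee}=n^{-2}\sum_\alpha\operatorname{tr}P_\alpha M\,\operatorname{tr}P_{\bar\alpha}M'+O([M][M']).\tag{6.19}$$

A *word of length $m\geq2$* is a product of $m$ copies of $K$, possibly with projections $P_\alpha$ between them. For such a word, $\mathbb E_nM_{ij}=O(1/n)$ and
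$$[M]\le C\|K\|^{m-2}\nu,\qquad\nu=n^{-1}S_4^{1/2}+\varphi\beta^{1/2}n^{-1/4}.$$
Also $[I],[P_\alpha]\le Cn^{-1/4}$.

For $p=1$, with $c$ the index of $e$ in $T_\alpha$,
$$S_{1,\alpha}'-S_{1,\alpha}=-\operatorname{tr}D(KP_\alpha K)_{ee}-K_{cc}+O(\chi|K_{cc}|).$$
For $p\ge2$, expand $\operatorname{tr}P_\alpha((I-I_e)(K+\Delta))^p$, where $I_e$ projects onto $e$. Use $(K+\Delta)_{\cdot e}=K_{\cdot e}D\sigma$. The increment consists of four kinds of terms.

1. One factor $\Delta$ gives $-\operatorname{tr}DM_{ee}$, with $M$ a word of length $p+1$.
2. Two factors $\Delta$ give $\operatorname{tr}DM_{ee}DM'_{ee}$, with words of total length $p+2$.
3. One factor $I_e$, with no $\Delta$ outside its two neighboring factors, gives $-\operatorname{tr}DM_{ee}DP_{ee}$. Here $M$ is a word of length $p$ and $P\in\{I,P_{\bar\alpha}\}$. By (6.19), each of these $p$ terms has main part $-S_{p,\alpha}/n$.
4. The remaining terms form $\mathcal R_p$.

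For $p=4$ we only need the sum over $\alpha$. The remainders satisfy
$$|\mathcal R_2|\le C\|K_{ee}\|^2,\qquad|\mathcal R_3|\le C\varphi^2(r_i+r_j),\qquad|\mathcal R_4|\le C\varphi^3\big(r_i+r_j+\|(K^3)_{ee}\|\big),$$
and $n\mathbb E_n\|(K^3)_{ee}\|\le C(S_2S_4)^{1/2}$.

Define $\mathcal E_1=n^{1/2}\nu+\varphi n^{1/4}$. For $p\ge2$, define
$$\begin{aligned}\mathcal E_p={}&n^{1/2}\|K\|^{p-1}\nu+n\|K\|^{p-2}\nu(\nu+n^{-1/4})+\varphi^4\|K\|^{p-2}(n\beta)^{1/2}+\varphi^4\|K\|^{p-1}\\&+\bar a\|K\|\operatorname{tr}|K|^p+n\mathbb E_n|\mathcal R_p|.\end{aligned}$$
The increments are $O(\mathcal E_p)$, with conditional variances $O(\mathcal E_p^2/n)$. The errors that (6.18) and (6.19) leave in the drifts are $O(\mathcal E_p)$.

For $p\geq2$, insert $\|K\|\le\varphi^{25}d^{1/4}L$ and $\nu\le\varphi^{50}(\beta d^{-1/2}+\beta^{1/2}n^{-1/4})$. The first four terms of $\mathcal E_p$ are then at most
$$\varphi^CdL^p\big(d^{(p-4)/4}+d^{(p-3)/4}n^{-1/4}\big).$$
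For $p=4$ we keep the dependence on $S_4$. Every term is at most $CN^{-\delta/2}S_4$, or at most $C\varphi^4S_4^\theta(dL^4)^{1-\theta}$ with $\theta\le3/4$. Together with (6.2) and (R2), these estimates give
$$\mathcal E_1\le\varphi^C/\kappa,\qquad\mathcal E_2\le\varphi^CN^{1-\delta}\kappa\beta^2,\qquad\mathcal E_3\le C\varphi^2dL^3,\qquad\mathcal E_4\le\varphi^{80}dL^4.\tag{6.20}$$
Write $\bar{\mathcal E}_p$ for the right sides.

It remains to collect the main terms. Put $b_{\alpha\alpha'}=n^{-1}\operatorname{tr}P_\alpha KP_{\alpha'}K\ge0$. Let $\tilde S_{p,\alpha}=S_{p,\alpha}$ for $p=1,3$, and $\tilde S_{2,\alpha}=S_{2,\alpha}-n\beta$. Then
$$\mathcal D\tilde S_{p,\alpha}=((p-1)\beta-p)\tilde S_{p,\alpha}+\sum_{\alpha'}b_{\alpha\alpha'}\tilde S_{p,\bar\alpha'}+O(\bar{\mathcal E}_p),\qquad p=1,2,3,$$
$$\mathcal DS_4=4(\beta-1)S_4+O(\bar{\mathcal E}_4).$$
For $p=2$ we used $\sum_{\alpha'}b_{\alpha\alpha'}=S_{2,\alpha}/n$. For $p=3,4$ we replaced factors $S_{2,\alpha}/n$ by $\beta$, using (R3). For $p=4$, the additional term $4S_{3,1}S_{3,2}/n$ is at most $4\varphi^{20}dL^4$.

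For $p\le3$, the vector $Y=\tilde S_p/\beta^p$ has drift $\mathcal BY+O(\bar{\mathcal E}_p/\beta^p+|Y|/n)$, where
$$(\mathcal BY)_\alpha=-\beta Y_\alpha+\sum_{\alpha'}b_{\alpha\alpha'}Y_{\bar\alpha'}.$$
By (R3), the operator $I+\mathcal B/n$ has norm at most $1+N^{-\delta/2}/n$ on $\ell^\infty$. For $p=4$ the same holds with $\mathcal B=0$.

The bounds $\bar{\mathcal E}_p/\beta^p$ do not decrease as $n$ decreases, and they dominate the initial values. Subtract the martingale from $Y$, bound it by Freedman's inequality, and iterate. This gives $|\tilde S_{p,\alpha}|\le\varphi^2\bar{\mathcal E}_p$ and $S_4\le\varphi^2\bar{\mathcal E}_4$. By (6.20), these bounds are stronger than (R3). Thus the chain reaches $n_*$ with probability at least $1-N^{C\delta}\kappa^2$.

### 6.6 The last block

At $n=n_*$ we have $\beta\asymp\kappa$ and $S_2\le N^{C\delta}$. Let $K^\circ$ be the compression of $K$ to $\{\mathbf 1_1,\mathbf 1_2\}^\perp$, with columns $k_a^\circ$.

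Call $a$ *heavy* if $r_a>\varphi^{-2}$. The number $h$ of heavy indices is at most $N^{C\delta}$, and $\mathbb Eh\le N^{1+C\delta}\kappa^4$ by (6.17). So two heavy indices are matched with probability at most $\mathbb Eh^2/n_*\le N^{C\delta}\kappa^2$.

Otherwise $K^\circ WK^\circ=\sum_iZ_{i\pi(i)}$, where $\pi$ is the remaining matching and
$$Z_{ij}=(k_i^\circ k_j^{\circ T}+k_j^\circ k_i^{\circ T})1\{i,j\text{ not both heavy}\}.$$
We have $\|Z_{ij}\|\le2\varphi^{-1/2}$ and $n^{-1}\sum\|Z_{ij}\|^2\le N^{C\delta}/n$. Since $\sum_{i\in T_1}k_i^\circ=0$, also $\|n^{-1}\sum Z_{ij}\|\le N^{C\delta}/n$.

We use the combinatorial Bernstein inequality [15, Corollary 10.3]. For an $n\times n$ array of symmetric $m\times m$ matrices with sum zero and norms at most $R$, it bounds $\mathbb P(\|\sum_iZ_{i\pi(i)}\|\ge x)$ by
$$2m\exp\Big(-\frac{x^2}{12n^{-1}\|\sum Z_{ij}^2\|+4\sqrt2Rx}\Big).$$
After centering, it gives $\|K^\circ WK^\circ\|\le1/2$ with probability at least $1-N^{-10}$.

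On this event $\|(\theta WK^\circ)^2\|\le1/2$ for $0\le\theta\le1$. Thus $W+K^\circ$ has the signature of $W$, and its inverse has norm at most $N^{C\delta}$. Together with the signatures of the pivots, this proves the first assertion of Proposition 6.1.

Finally consider (6.1). By (6.4), (6.5) and (6.16), the summand at time $n$ satisfies three bounds:

- its conditional mean has $L^4$ norm at most $N^{C\delta}\kappa/n$;
- its conditional second moment has $L^2$ norm at most $N^{C\delta}\kappa^2/n$;
- its fourth moment is at most $N^{C\delta}t/n^2$.

The Burkholder–Rosenthal inequality shows that the stopped sum is small.

The last term of (6.1) is at most $|u^TWv|+N^{C\delta}\|K^\circ Wu\|\|v\|$. For vectors orthogonal to both $\mathbf 1_\alpha$, we have $\mathbb E_W(u^TWv)^2\le C\|u\|^2\|v\|^2/n$. By (6.16), the last term therefore has second moment at most $N^{C\delta}\kappa^2/n_*\le N^{-1+C\delta}$. It is bounded by $N^{C\delta}$, so it is small too. This proves Proposition 6.1. ∎

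## 7 Proof of the loop equations

### 7.1 Switching

Again $K=A\oplus B$. Put $M=K^2-I$, and let $M_d$ be its diagonal part. Let $\mathcal X$ be the set of products of at most five of $P_1,P_2,K,M_d$. Take $\mathcal U$ to consist of the vectors $Xe_a$ and $X\mathbf 1/\sqrt N$ with $X\in\mathcal X$. The estimates below extend to bounded linear combinations of these matrices. All expectations include $1_{\mathcal G}$.

Choose $i,k$ independently and uniformly in $I_1$, and put
$$p=e_i-e_k,\qquad q=Wp,\qquad\Theta=I-pp^T,\qquad W'=\Theta W\Theta=W-pq^T-qp^T.$$
For fixed $i,k$, the matching $W'$ is uniform. In this section a prime on a random quantity denotes its value at $W'$, except in $s'(w)$.

Let $\Lambda$ be the sum of $N^{-1/3}$, of the $|X_{ik}|$ with $X\in\mathcal X$, and of the variables (5.1) over $u,v\in\{Xe_i,Xe_k:X\in\mathcal X\}$. Then $\Lambda$ is small. For a small constant $c$, the event
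$$\mathcal A=\{W,W'\in\mathcal G,\ \Lambda\le c\}$$
has complement of probability at most $N^{-2/3+C\delta}$. On $\mathcal A$ we have $i\ne k$.

Suppose $f=f(W,i)$ satisfies $|f|\le C\Lambda$. Suppose $f'=g+O(\Lambda^m)$ on $\mathcal A$, where $|g|\le C(\Lambda+\Lambda^2)$. Use the invariance of the law of $W$, and Hölder's inequality on $\mathcal A^c$. This gives
$$\mathbb Ef=\mathbb Eg+\begin{cases}O(N^{-2/3+C\delta}),&m=2,\\O(N^{-3/4+C\delta}),&m=3.\end{cases}\tag{7.1}$$

Let $\mathcal P$ be the projection onto $\mathcal V$, and put $K_z=K-z$. We have the exact identity
$$GW=\mathcal P-GK_z.\tag{7.2}$$
With $V=(p,q)$, it gives $V^TGV=2\sigma+\varepsilon$, where on $\mathcal A$
$$\varepsilon_{11}=G_{pp},\qquad\varepsilon_{12}=-(GK_z)_{pp},\qquad\varepsilon_{22}=(K_zGK_z-K_z)_{pp}$$
are $O(\Lambda)$. The Woodbury formula gives
$$G'=G-GV(\sigma+\varepsilon)^{-1}V^TG.\tag{7.3}$$
Also $\|GV\|^2\le CN^{2/3}\Lambda$.

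### 7.2 Traces with deterministic matrices

**Lemma 7.1.** *Put $\langle X\rangle=\operatorname{tr}X/(2N)$. For $X,Y\in\mathcal X$ and $z,\zeta\in\ell\mathbb D$, the variables*
$$N^{-2/3}\operatorname{tr}(X-\langle X\rangle)G(z),\qquad N^{-4/3}\big(\operatorname{tr}XG(z)YG(\zeta)-\langle X\rangle\langle Y\rangle\operatorname{tr}G(z)G(\zeta)\big)$$
*have $L^2$ norm at most $N^{-1/18+C\delta}$.*

*Proof.* Let $\mathcal S$ be $G(z)$ or $N^{-2/3}G(z)YG(\zeta)$. First suppose that $X$ is traceless and supported on $I_1$. Put $\mathcal O=N^{-2/3}\operatorname{tr}\mathcal SX$ and $v=Xe_i$.

For $u=e_i$ or $v$, (7.3) gives $G'u=G\Theta u+GV\,O(\Lambda)$ on $\mathcal A$. Hence
$$\mathcal S'_{iv}=\langle e_k,\mathcal S(v-X_{ii}p)\rangle+O(\Lambda^2).$$
The main term averages to zero over $i,k$, because $\mathcal S$ annihilates $\mathbf 1_1$ on both sides and $\operatorname{tr}X=0$.

The trace norm of $G'-G$ is $O(N^{2/3}\Lambda)$, so $|\mathcal O'-\mathcal O|\le N^{C\delta}\Lambda$. Apply (7.1) to $f=\mathcal S_{iv}\bar{\mathcal O}/(1+|\mathcal O|^2)^{1/2}$. It gives
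$$\mathbb E\min(|\mathcal O|,|\mathcal O|^2)\le N^{-1/3+C\delta}.$$
By Theorem 5.1, $\mathbb E|\mathcal O|^4\le N^{1/3+C\delta}$. Hölder's inequality then gives $\mathbb E|\mathcal O|^2\le N^{-1/9+C\delta}$. The same holds on $I_2$.

It remains to treat $X=P_1-P_2$. By (7.2), the difference between $\operatorname{tr}P_2\mathcal S=\operatorname{tr}P_1W\mathcal SW$ and $\operatorname{tr}P_1K\mathcal SK$ has $L^2$ norm at most $N^{1/2+C\delta}$. Here we use Theorem 5.1 to bound $\|G\|_F$. Since $KP_1K-P_1$ is traceless, the first case applies to it. For the second assertion, apply the result first to $X$ and then to $Y$. ∎

By Cauchy's formula, these estimates may be differentiated in the spectral parameters at the points allowed in Theorem 5.2. Each derivative costs a factor $N^{2/3+C\delta}$.

### 7.3 Proof of Theorem 5.2

Let $z=\ell w$, $v=Me_i$, $\mu=\langle p,v\rangle=M_{ii}-M_{ki}$ and $\Gamma=GK$. In (7.3), expand
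$$(\sigma+\varepsilon)^{-1}=\sigma-\sigma\varepsilon\sigma+\sigma\varepsilon\sigma\varepsilon\sigma+O(\Lambda^3).$$
By (7.2), $G_{iq}=1-(GK_z)_{ip}$ and $G_{qv}=\mu-(GK_z)_{vp}$. On $\mathcal A$ we obtain
$$G'_{iv}=G_{kv}-\mu G_{kp}+\Gamma_{vp}G_{kp}+G_{pv}\Gamma_{kp}-\mu(\Gamma_{kp}G_{pp}+G_{kp}\Gamma_{pp})+O(\Lambda^3+|z|\Lambda^2).$$
Taking the trace in (7.3), with $\zeta=\ell w'$, gives
$$F'=F+2\ell\sum_{w'}(G(\zeta)^2K)_{pp}\frac{\partial F}{\partial s(w')}+O(\Lambda^2).$$

Apply (7.1) to $f=G_{iv}F$. We may replace $\mu$ by $M_{ii}$, since $\mathbb E|M_{ki}|\Lambda\le N^{-5/6+C\delta}$. The first order term $(G_{kv}-M_{ii}G_{kp})F$ then averages exactly to zero.

Expand $p=e_i-e_k$ in the second order terms. Each is a product of two entries indexed by $i,k$, possibly multiplied by $M_{ii}$. There are four cases.

1. Two $(i,i)$ entries never occur together. Two $(k,k)$ entries occur only with the factor $M_{ii}$, and so average to zero.
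2. A diagonal entry times an off-diagonal entry has average $O(N^{-7/6+C\delta})$ in $L^1$. Indeed, summing the off-diagonal entry over its free index produces a vector $X\mathbf 1/\sqrt N$ in $\mathcal U$.
3. An $(i,i)$ entry times a $(k,k)$ entry gives a product of two traces.
4. Two off-diagonal entries give a trace containing two resolvents, or a derivative of such a trace.

Evaluate the last two cases by Lemma 7.1. The matrices $P_1M$, $P_1K$, $P_1M_d$ and $P_1KM_d$ are traceless. So only three products survive:
$$-(MGK)_{ii}G_{kk},\qquad-(GM)_{ki}(GK)_{ki},\qquad-2\ell(GM)_{ki}(G(\zeta)^2K)_{ki}.$$
We have $N^{-1}\operatorname{tr}P_1MK=\gamma_A$. Hence their averages are, to the required precision, $-\gamma_A(2N\ell)^{-2}$ times
$$s(w)^2,\qquad s'(w),\qquad2\partial_{w'}\frac{s(w)-s(w')}{w-w'}$$
respectively.

Add the same identity for $I_2$, and use $(2N\ell)^2=\gamma/\ell$. This gives
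$$\mathbb E\frac{\operatorname{tr}GM}{2N}F=-\ell\,\mathbb E\Big[(s(w)^2+s'(w))F+2\sum_{w'}\partial_{w'}\frac{s(w)-s(w')}{w-w'}\frac{\partial F}{\partial s(w')}\Big]+O(\ell N^{-1/20}).$$

On the other hand, two applications of (7.2) give
$$\operatorname{tr}G=\operatorname{tr}WGW=(2N-2)z+\operatorname{tr}K_z^2G.$$
By Theorem 5.1, it follows that $\operatorname{tr}GM/(2N)=-z+O(N^{-1+C\delta})$ in $L^1$. Substitute $z=\ell w$ and divide by $\ell$. This proves (5.2), and completes the proof of Theorem 2.1. ∎
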